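\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\hv}{\hat v}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fq}{\mathfrak q}
\newcommand{\jb}[1]{\langle #1\rangle}
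\renewcommand{\Re}{\operatorname{Re}}

\title{Kink instability of straight and toroidal pinches\\ in the relativistic Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pinch is a column of collisionless plasma confined by the magnetic field of its own current. We consider circular pinches of the relativistic Vlasov--Maxwell system whose distributions depend on the energy and the axial momentum. We prove that every electrically neutral such pinch has an exponentially growing mode, whatever uniform axial magnetic field is applied. No spectral, monotonicity or smallness condition is imposed, and the Bennett pinch is included. The same holds for charged monotone pinches with decreasing pressure. We find the long-wave growth rates and show that the instability persists in thin tori. In particular, there are confined axisymmetric equilibria in $\R^3$ which are unstable although they have no axisymmetric growing mode.
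\end{abstract}

\tableofcontents

\section{Introduction}
We prove that the kink instability occurs in the relativistic Vlasov--Maxwell (RVM) system. The plasma consists of finitely many species $\alpha$, with charge-to-mass ratios $q_\alpha\ne0$ and mass densities $f_\alpha\geq0$ on the phase space $\R^3\times\R^3$. Let $v$ be the momentum per unit mass, $\jb v=\sqrt{1+|v|^2}$ and $\hv=v/\jb v$. The equations are
\begin{gather}
\partial_tf_\alpha+\hv\cdot\nabla f_\alpha+q_\alpha\big(E+E^{ext}+\hv\times(B+B^{ext})\big)\cdot\nabla_vf_\alpha=0,\\
\partial_tE=\nabla\times B-j,\qquad \partial_tB=-\nabla\times E,\qquad\nabla\cdot E=\rho,\qquad\nabla\cdot B=0,\\
J=(\rho,j)=\sum_\alpha q_\alpha\int(1,\hv)f_\alpha\,dv,\label{eq:J}
\end{gather}
where $E^{ext},B^{ext}$ are given static fields. We drop the index $\alpha$ from now on. An unlabelled $\sum$ runs over the species.

\paragraph{Novelty of the results.}
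Three features distinguish the results from the existing theory of confined equilibria.

\emph{Perturbations that break the symmetry:} the criteria of Lin and Strauss \cite{LS07,LS08} and of Ben-Artzi and Holding \cite{BH} concern perturbations that are invariant along the current. Ours are not, and they can grow when no symmetric perturbation does.

\emph{No spectral hypothesis:} those criteria reduce instability to an eigenvalue count, which must then be checked for each equilibrium. Here whole classes of equilibria are proved to be unstable.

\emph{Explicit growth rates:} at long wavelengths the rates depend only on the total current, the total charge and the applied field.

\subsection{Main results}
\paragraph{The physical setting.}
In the \emph{straight case} the equilibrium is independent of $x_3$ and invariant under rotations of $x=(x_1,x_2)$. We write $r=|x|$. The external fields are $E^{ext}=0$ and $B^{ext}=b\,\mathbf e_3$, where $b\in\R$ is arbitrary. In the \emph{toroidal case} the equilibrium is an axisymmetric ring in $\R^3$. There are no walls in either case.

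\paragraph{The equilibrium.}
A \emph{pinch} is a non-zero steady state of the form
\begin{equation}\label{eq:pinch}
f^0=\mu(e,p),\qquad e=\jb v+q\Phi(r),\qquad p=v_3+qA(r),
\end{equation}
where $0\le\mu\in C^1(\R^2)$ and the radial potentials $\Phi,A\in C^2(\R^2)$ solve $-\Delta\Phi=\rho^0$ and $-\Delta A=j^0$. Here $J^0=(\rho^0,0,0,j^0)$ is the current \eqref{eq:J} of $f^0$. As part of the definition we require that
\begin{equation}\label{eq:decay}
(\mu+|\mu_e|+|\mu_p|)(e,p)\le C\jb x^{-\gamma}\jb v^{-6}\qquad\text{for some }\gamma\ge4.
\end{equation}
This allows every compactly supported $f^0$, and also the Bennett pinch, for which $\gamma=4$ (see Section~\ref{sec:examples}). The charge per unit length and the total current are
\[
Q=\int\rho^0\,dx,\qquad I=\int j^0\,dx.
\]
They always satisfy $|I|>|Q|$, see \eqref{eq:bennett}. A pinch is \emph{neutral} if $\rho^0\equiv0$, and \emph{monotone} if $\mu_e\le0$ for every species. It is \emph{magnetically dominated} if $|\Phi'(r)|<|A'(r)|$ for all $r>0$. By \eqref{eq:balance} below, this last property holds whenever the pressure decreases strictly outwards within the plasma.

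\paragraph{The main results.}
\begin{definition}[Spectral instability]
A \emph{growing mode} of a pinch, with wave number $k\in\R$, is a distributional solution
\[
e^{\lambda t+ikx_3}\big(f(x,v),E(x),B(x)\big),\qquad\Re\lambda>0,
\]
of the linearised system, with $f,E,B\in L^2$ and $(E,B)\neq0$. The pinch is \emph{spectrally unstable} if it has a growing mode.
\end{definition}

\begin{theorem}[Spectral instability: straight case]\label{thm1}
Let $b\in\R$. A pinch is spectrally unstable if
\begin{enumerate}[(i)]
\item it is neutral, or
\item it is monotone and magnetically dominated.
\end{enumerate}
More precisely, all these pinches are non-degenerate in the sense of Definition~\ref{def:nd}, and every non-degenerate pinch has growing modes for a non-empty open set of wave numbers.
\end{theorem}

\begin{theorem}[Growth rates]\label{thm2}
In each of the following cases a non-degenerate pinch has a growing mode for every sufficiently small $k\ne0$, with the stated behaviour as $k\to0$.
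\begin{enumerate}[(a)]
\item If $b=0$, then
\[
\lambda=\frac{(I^2-Q^2)|k|-2iIQk}{I^2+Q^2}+o(k).
\]
\item If $b\ne0$, $Q=0$ and $\gamma>4$, then
\[
\lambda=(1+o(1))\left(\frac{8\pi|bk|}{|I|\log(1/|k|)}\right)^{1/2}.
\]
\end{enumerate}
\end{theorem}

The next two results concern compactly supported axisymmetric equilibria in $\R^3$, which is the geometry of \cite{LS08,BH}. The terms used are defined in Section~\ref{sec:introtor}.

\begin{theorem}[Spectral instability: toroidal case]\label{thm3}
Consider rings of major radii $R_n\to\infty$ that converge to a non-degenerate pinch, for instance to any compactly supported neutral pinch. Then all but finitely many of the rings are spectrally unstable. In fact, let $(\lambda,k)$ belong to a growing mode of the pinch, and let $N_n$ be integers with $N_n/R_n\to k$. For large $n$ the $n$th ring has a growing mode with toroidal number $N_n$ and exponent $\lambda_n$, where $\lambda_n\to\lambda$.
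\end{theorem}

\begin{theorem}[Symmetric stability does not imply stability]\label{thm4}
There are compactly supported axisymmetric equilibria in $\R^3$, in an external magnetic field, which are spectrally unstable but have no axisymmetric growing mode. On their support they are functions of the energy and the canonical angular momentum, strictly decreasing in the energy.
\end{theorem}

\begin{remark}
All results concern the linearised system. We do not treat columns whose distribution also depends on the angular momentum about the axis of the column. For charged pinches outside class (ii), non-degeneracy remains a hypothesis.
\end{remark}

The proofs run as follows. We look for solutions proportional to $e^{\lambda t+\sigma x_3}$, with $\Lambda=(\lambda,\sigma)$ in the tube
\[
\mathbb T=\{\Lambda\in\C^2:\Re\lambda>|\Re\sigma|\}.
\]
Eliminating the distribution and the fields gives a Fredholm equation $\cM^\Lambda J=0$ for the perturbed current. It is not self-adjoint, so there are no negative eigenvalues to count. Instead we perturb the solution at $\Lambda=0$ that comes from a sideways translation of the column. Zero frequency is embedded in the spectrum of both the transport and the Maxwell operators, and the planar Green's function diverges there. The perturbation is nevertheless possible, because the force on a particle is the derivative of its momentum along its orbit. We obtain a scalar dispersion relation whose leading terms are
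\begin{equation}\label{eq:formal}
\frac{\log(1/|\Lambda|)}{2\pi}\Big((I^2+Q^2)(\lambda^2+\sigma^2)+4IQ\lambda\sigma\Big)-2ib\,(Q\lambda+I\sigma).
\end{equation}
Since $|I|>|Q|$, it has zeros in $\mathbb T$. A maximum principle then gives a zero with imaginary $\sigma$, that is, with a real wave number.

The reduction requires that translation be the only zero-frequency solution in its symmetry class. Without monotonicity, orbits that close up after one radial oscillation could create others. We show that in a neutral pinch these orbits always have measure zero.

\subsection{Previous results}
\paragraph{Kinetic stability theory.}
Guo \cite{Guo} constructed magnetic equilibria that are stable under symmetric perturbations. Lin and Strauss \cite{LS07,LS08} found a sharp linear criterion for monotone equilibria; see also \cite{Lin}, and \cite{NS,Zhang} for domains with walls. Sufficient conditions for the instability of non-monotone equilibria are due to Ben-Artzi \cite{BA} and, on unbounded domains, to Ben-Artzi and Holding \cite{BH}. The work closest to ours is that of Holmer and Zhang \cite{HZ1,HZ2}, who use non-relativistic particles. They construct pinch equilibria and prove, among other things, that the Bennett pinch is spectrally stable under $x_3$-independent perturbations. In all these stability results the perturbation preserves the symmetry whose momentum enters $\mu$.

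\paragraph{The kink instability.}
In magnetohydrodynamics the instability goes back to Kruskal and Schwarzschild \cite{KS} and to Shafranov \cite{Sh}. Both mechanisms in \eqref{eq:formal}, the logarithmic self-force of a bent current and the force of the axial field on it, are classical in that theory. Bian, Guo and Tice \cite{BGT} proved that the magnetohydrodynamic $z$-pinch is linearly unstable. Kinetic effects can reduce the growth rate considerably, as computations with kinetic ions and fluid electrons show \cite{RACS}. We know of no earlier proof of the instability for the Vlasov--Maxwell system.

\paragraph{Sources of the method.}
Integration along equilibrium orbits is standard, and we use it in the resolvent form and the Lorenz gauge of \cite{BH}. Long-wave modulation of a symmetry mode is familiar from the transverse instability of solitary waves \cite{ZR,RT}. The principle that a stable causal system has no modes in $\mathbb T$ is known in relativistic hydrodynamics \cite{HSSW,Gav}. Lemma~\ref{lem:tube} proves the version that we need.

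\subsection{The straight case}
\subsubsection{Equilibrium}
The total fields are $E^0=-\nabla\Phi$ and $B^0=(\partial_2A,-\partial_1A,b)$, and the transport operator is
\[
\cD=\hv_1\partial_1+\hv_2\partial_2+q(E^0+\hv\times B^0)\cdot\nabla_v.
\]
Its coefficients are bounded and $C^1$. Its flow is global and preserves volume, $e$, $p$ and
\[
L=x_1v_2-x_2v_1+\tfrac12qbr^2.
\]
Let $P(r)=\sum\int v_1\hv_1f^0\,dv$ be the transverse pressure. Multiplying $\cD f^0=0$ by $v_1$ and integrating in $v$ gives $P'=j^0A'-\rho^0\Phi'$. The field equations then give $\big(r^2(A'^2-\Phi'^2)\big)'=-2r^2P'$, so that
\begin{equation}\label{eq:balance}
r^2(A'^2-\Phi'^2)=4\int_0^r\big(P(s)-P(r)\big)s\,ds.
\end{equation}
As $r\to\infty$ we have $-2\pi r(\Phi',A')\to(Q,I)$ and $r^2P\to0$. This yields the Bennett relation
\begin{equation}\label{eq:bennett}
I^2-Q^2=8\pi\int P\,dx>0.
\end{equation}

\subsubsection{Linearisation}
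For perturbations proportional to $e^{\lambda t+\sigma x_3}$ we write $\nabla_\sigma=(\partial_1,\partial_2,\sigma)$ and
\[
\tau=\lambda+\sigma\hv_3,\qquad\cT=\tau+\cD,\qquad m=\lambda\mu_e-\sigma\mu_p,\qquad\kappa=\sqrt{\lambda-\sigma}\sqrt{\lambda+\sigma}.
\]
Square roots and logarithms take their principal values, so $\Re\kappa>0$ on $\mathbb T$. The linearised system is
\begin{subequations}\label{eq:lin}
\begin{gather}
\cT f=-q(E+\hv\times B)\cdot(\mu_e\hv+\mu_p\mathbf e_3),\label{eq:linV}\\
\lambda E=\nabla_\sigma\times B-j,\quad\lambda B=-\nabla_\sigma\times E,\quad\nabla_\sigma\cdot E=\rho,\quad\nabla_\sigma\cdot B=0.\label{eq:linM}
\end{gather}
\end{subequations}

\subsubsection{Functional spaces}
Let $w=|\mu_e|+|\mu_p|$, which is constant along the flow, and put
\[
\fL=L^2(w\,dx\,dv),\qquad\fX=L^2(\jb x^4dx;\C^4),\qquad\fY=L^2(\jb x^{-4}dx;\C^4).
\]
The flow acts unitarily on $\fL$, so its generator $\cD$ is skew-adjoint. Hence
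\begin{equation}\label{eq:res}
\|\cT^{-1}\|\le(\Re\lambda-|\Re\sigma|)^{-1}\qquad\text{on }\mathbb T.
\end{equation}
Let $\Pi$ be the orthogonal projection onto $\ker\cD$. Multiplication by $\mu_e/w$ or $\mu_p/w$ commutes with $\cT^{-1}$ and with $\Pi$.

Currents $J=(\rho,j)\in\fX$ and potentials $U=(\phi,a)\in\fY$ are paired by the Hermitian form
\[
[J,U]=\int(j\cdot\bar a-\rho\bar\phi)\,dx,\qquad [U,J]=\overline{[J,U]}.
\]
To a potential $U$ we associate $h_U=\hv\cdot a-\phi\in\fL$.

Let $O_\theta$ be the rotation by the angle $\theta$ about $\mathbf e_3$. The subspaces of azimuthal number one, $\fX_1$ and $\fY_1$, are defined by $J(O_\theta x)=e^{i\theta}O_\theta J(x)$, where $O_\theta$ acts on the vector part of $J$. Likewise $\fL_1$ is defined by $h(O_\theta x,O_\theta v)=e^{i\theta}h(x,v)$. The constant functions in $\fY_1$ are the multiples of
\[
\nu=(0,1,i,0).
\]

\subsubsection{The operators}
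For $\Lambda\in\mathbb T$ define
\begin{align*}
\cV U&=\sum q^2\int(1,\hv)(\mu_e\phi+\mu_pa_3)\,dv,&
\cR^\Lambda U&=\sum q^2\int(1,\hv)\,m\,\cT^{-1}h_U\,dv,\\
\cG^\Lambda&=(\kappa^2-\Delta)^{-1},&
\cM^\Lambda&=1-(\cV+\cR^\Lambda)\cG^\Lambda.
\end{align*}
The zero-frequency operators depend on the direction $s=\sigma/\lambda$, which lies in the connected set $\mathbb S=\C\setminus\{s\in\R:|s|\ge1\}$. They are
\begin{align*}
\cR^0_sU&=\sum q^2\int(1,\hv)(\mu_e-s\mu_p)(1+s\Pi\hv_3\Pi)^{-1}\Pi h_U\,dv,\\
\cG^0J&=-\frac1{2\pi}\log|\cdot|*J,\qquad\qquad\cM^0_s=1-(\cV+\cR_s^0)\cG^0.
\end{align*}
All these operators commute with rotations. By parity, $\cV U$ has no transverse components. Since $\int(\mu_p+\hv_3\mu_e)\,dv=\int\partial_{v_3}f^0\,dv=0$, we also have $[\cV U,U']=[U,\cV U']$.

Put $\partial=\partial_1+i\partial_2$. The \emph{translation mode} is
\[
U_*=\partial(\Phi,0,0,A)\in\fY_1,\qquad J_*=\partial J^0\in\fX_1.
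\]
Differentiating the equilibrium equations gives
\begin{equation}\label{eq:trans}
\cV U_*=J_*,\qquad\cG^0J_*=U_*,\qquad |U_*|\le C\jb x^{-1}.
\end{equation}
We shall see in Lemma~\ref{lem:M} that $\cM_s^0J_*=0$ for all $s$.

\begin{definition}[Non-degeneracy]\label{def:nd}
A pinch is \emph{non-degenerate} if the kernel of $\cM^0_0$ in $\fX_1$ is spanned by $J_*$.
\end{definition}

\subsection{The toroidal case}\label{sec:introtor}
Given $R>0$, write the points of $\R^3$ as $(\varrho\cos\vartheta,\varrho\sin\vartheta,x_1)$ with $\varrho=R+x_2$. Express all vectors, including $v$, in the right-handed frame formed by the vertical, radial and azimuthal unit vectors, in that order. A \emph{ring} of major radius $R$ is a $C^1$ steady state, with any external fields, which is independent of $\vartheta$ in this frame and whose distributions have compact support in $\{\varrho>0\}\times\R^3$.

Consider rings with major radii $R_n\to\infty$, distributions $f^0_n$ and total fields $(E^0_n,B^0_n)$. They \emph{converge to a pinch} if the $f_n^0$ are supported in a fixed compact set of the $(x,v)$-space, $f^0_n\to f^0$ in $C^1$, and $(E^0_n,B^0_n)\to(E^0,B^0)$ locally uniformly in $x$.

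A \emph{growing mode} of a ring, with \emph{toroidal number} $N\in\mathbb Z$, is a square integrable solution of the linearised system proportional to $e^{\lambda t+iN\vartheta}$, with $\Re\lambda>0$, $(E,B)\ne0$ and $f$ supported in the support of the equilibrium. It is axisymmetric if $N=0$. A ring that has a growing mode is called spectrally unstable.

\subsection{Organization of the paper}
Section~\ref{sec:background} contains three lemmas on holomorphic operator families. We derive the equation $\cM^\Lambda J=0$ in Section~\ref{sec:equiv} and reduce it to a scalar equation in Section~\ref{sec:solve}. Theorems~\ref{thm1}--\ref{thm3} are proved in Section~\ref{sec:proofs}. The operator estimates used along the way are proved in Section~\ref{sec:properties}. Examples, and the proof of Theorem~\ref{thm4}, are in Section~\ref{sec:examples}.

\section{Background, Definitions and Notation}\label{sec:background}
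We write $\eps=|\lambda|+|\sigma|$. Estimates as $\eps\to0$ are uniform on each cone
\[
\mathbb T_\delta=\{\Lambda\ne0:\Re\lambda-|\Re\sigma|\ge\delta\eps\},\qquad\delta>0.
\]
On such a cone $\|\cT^{-1}\|=O(1/\eps)$, $|\kappa|$ is comparable to $\eps$, and $\arg\kappa$ stays away from $\pm\pi/2$. The symbol $O(\eps^{c-})$ means $O(\eps^{c'})$ for every $c'<c$. With $\gamma_E$ denoting Euler's constant, we put
\[
\ell=-\log(\kappa/2)-\gamma_E=\log(1/\eps)+O(1),\qquad\Xi=Q\lambda+I\sigma.
\]
Finally, let $Z=1$ if $\gamma>4$ and $Z=\sqrt{\log(1/\eps)}$ if $\gamma=4$, and let $Z_*=1+|b|Z$.

\subsection{Basic facts}
A \emph{Fredholm family} is a holomorphic family of operators on a Hilbert space, each of the form identity plus compact. Its \emph{singular points} are those where it is not invertible, or equivalently not injective. Locally they are the zeros of a holomorphic function, namely the determinant of a finite-dimensional reduction. On a connected open subset of $\C$, either every point is singular or the singular points are isolated. This is the analytic Fredholm theorem \cite[Chapter VII, \S1]{Kato}. Below, $\mathbb D\subset\C$ is a closed disc.

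\begin{lemma}\label{lem:persist}
Let $\cM_n$ and $\cM$ be Fredholm families near $\mathbb D$, with $\cM_n\to\cM$ in norm, uniformly on $\mathbb D$. If $\cM$ has a singular point in $\mathbb D$ but none on $\partial\mathbb D$, then $\cM_n$ has a singular point in $\mathbb D$ for large $n$.
\end{lemma}
\begin{proof}
The inverses $\cM_n^{-1}$ are uniformly bounded on $\partial\mathbb D$ for large $n$. If they existed on all of $\mathbb D$ along a subsequence, the maximum principle would bound them there. Then $\cM$ would be injective throughout $\mathbb D$.
\end{proof}

\begin{lemma}\label{lem:wind}
Let $\cM$ be a Fredholm family near $\mathbb D$, $J_\sharp$ a vector and $\varpi$ a bounded linear functional. Suppose that for each $z\in\partial\mathbb D$ there is a vector $J(z)$ with
\[
\cM(z)J(z)=d(z)J_\sharp,\qquad\varpi(J(z))=1,
\]
where $d:\partial\mathbb D\to\C\setminus\{0\}$ is continuous and has winding number one. Then $\cM$ has a singular point in $\mathbb D$.
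\end{lemma}
\begin{proof}
Otherwise $\varpi(\cM(z)^{-1}J_\sharp)$ is holomorphic near $\mathbb D$. On $\partial\mathbb D$ it equals $1/d$, whose winding number is $-1$. This contradicts the argument principle.
\end{proof}

\subsection{From complex to real wave numbers}
\begin{lemma}\label{lem:tube}
Let $\Sigma$ be the singular set of a Fredholm family on $\mathbb T$. Suppose that $\Sigma\ne\emptyset$ and that $\Re\lambda-|\Re\sigma|$ is bounded on $\Sigma$. Then $\Sigma$ contains a point with $\Re\sigma=0$.
\end{lemma}
\begin{proof}
Suppose not. After replacing $\sigma$ by $-\sigma$ if necessary, $\Sigma_+=\Sigma\cap\{\Re\sigma>0\}$ is non-empty. Fix $\eta>0$ so small that
\[
u=\Re\big(\lambda-\sigma-\eta\sqrt{\lambda-\sigma}-\eta\sqrt\sigma\big)
\]
takes a value $c>0$ on $\Sigma_+$. The set $\Sigma_+\cap\{u\ge c\}$ is bounded, because $\Re\sqrt z\ge\sqrt{|z|/2}$ when $\Re z\ge0$. Its limit points satisfy $\Re(\lambda-\sigma)\ge c$ and $\Re\sigma\ge0$. They therefore lie in $\mathbb T$, hence in $\Sigma$, and hence in $\Sigma_+$. So the set is compact, and $u$ attains its maximum over $\Sigma_+$ on a compact set.

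Among the maximum points choose one where $|\lambda|^2+|\sigma|^2$ is largest. By Puiseux's theorem, each zero of a holomorphic function of two variables is the centre of a non-constant holomorphic disc of zeros. Take a small such disc in $\Sigma_+$ through the chosen point. On it $u$ is harmonic and has an interior maximum, so $u$ is constant. Then $|\lambda|^2+|\sigma|^2$ also has an interior maximum on the disc, which is impossible for a non-constant holomorphic map.
\end{proof}

\section{An equivalent problem}\label{sec:equiv}
\subsection{The straight case}
\subsubsection{Inverting the linearised Vlasov equation}
Let $U=(\phi,a)\in H^1(\R^2)$, $E=-\nabla_\sigma\phi-\lambda a$ and $B=\nabla_\sigma\times a$. Then
\[
\hv\cdot E=-\cT\phi-\lambda h_U,\qquad(E+\hv\times B)_3=\sigma h_U-\cT a_3.
\]
Since $\mu_e$ and $\mu_p$ are constant along the flow, \eqref{eq:linV} is solved by
\begin{equation}\label{eq:f}
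f=q\big(\mu_e\phi+\mu_pa_3+m\,\cT^{-1}h_U\big).
\end{equation}
Here $f/w$ belongs to the domain of $\cD$ in $\fL$, and $f\in L^1\cap L^2(\R^5)$. The current of $f$ is $(\cV+\cR^\Lambda)U$.

\subsubsection{Reformulating Maxwell's equations}
\begin{lemma}\label{lem:equiv}
$\cM^\Lambda$ is a Fredholm family on $\mathbb T$, acting in $\fX$ and in $\fX_1$. At each singular point, \eqref{eq:lin} has a square integrable solution with $(E,B)\ne0$. Moreover, $\Re\lambda-|\Re\sigma|$ is bounded on the singular set.
\end{lemma}
\begin{proof}
By \eqref{eq:decay} and the Cauchy--Schwarz inequality, $\cV$ and $\cR^\Lambda$ are bounded from $\fY$ to $\fX$. The kernels of $\cG^\Lambda$ and $\cG^0$ are $O(1+|\log|x-y||)$, so these operators are Hilbert--Schmidt from $\fX$ to $\fY$. The dependence on $\Lambda$ is holomorphic. This proves the first claim.

Let $\cM^\Lambda J=0$ with $J\ne0$. Put $U=\cG^\Lambda J\in H^2(\R^2)$ and define $E,B,f$ as above. Then \eqref{eq:linV} holds and the current of $f$ is $J$. The right-hand side of \eqref{eq:linV} is a divergence in $v$, so integration in $v$ gives $\lambda\rho+\nabla_\sigma\cdot j=0$. It follows that
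\[
(\kappa^2-\Delta)(\lambda\phi+\nabla_\sigma\cdot a)=0,
\]
whence $\lambda\phi+\nabla_\sigma\cdot a=0$. Under this gauge condition, $(\kappa^2-\Delta)U=J$ gives Maxwell's equations \eqref{eq:linM}. They show that $(E,B)\ne0$, since $J\ne0$.

Finally let $c=\Re\lambda-|\Re\sigma|$. Equations \eqref{eq:linV} and \eqref{eq:res} give $c\|f/w\|_\fL\le C\|(E,B)\|_{L^2}$. The energy identity for \eqref{eq:linM} gives
\[
c\|(E,B)\|_{L^2}\le\|j\|_{L^2}\le C\sum\|f/w\|_\fL.
\]
The constants do not depend on $\Lambda$, so $c$ is bounded.
\end{proof}

\subsection{The toroidal case}\label{sec:equivtor}
In the setting of Theorem~\ref{thm3}, let $\Omega\subset\R^2$ be an open disc containing the $x$-supports of all the equilibria. We identify a function of $(x,v)$ with its product with $e^{iN_n\vartheta}$. The transport operator becomes
\[
\cD_n=\hv_1\partial_1+\hv_2\partial_2+\frac{iN_n\hv_3}{\varrho}+q(E^0_n+\hv\times B^0_n)\cdot\nabla_v+\frac{\hv_3}\varrho(v_3\partial_{v_2}-v_2\partial_{v_3}).
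\]
It is skew-adjoint in $L^2(\varrho\,dx\,dv)$ on the compact invariant set $\operatorname{supp}f_n^0$.

For $\Re\lambda>0$ define $\cG_n^\lambda:L^2(\Omega)\to H^1(\Omega)$ by applying $(\lambda^2-\Delta_{\R^3})^{-1}$ to the Cartesian components and restricting to $\Omega$. Define $\cK_n^\lambda:H^1(\Omega)\to L^2(\Omega)$ by sending a potential $(\phi,a)$, with fields $E=-\nabla\phi-\lambda a$ and $B=\nabla\times a$, to the current of
\begin{equation}\label{eq:fn}
f_n=-q(\lambda+\cD_n)^{-1}\big((E+\hv\times B)\cdot\nabla_vf^0_n\big).
\end{equation}
Then $\cM_n^\lambda=1-\cK_n^\lambda\cG_n^\lambda$ is a Fredholm family on $\{\Re\lambda>0\}$. At a singular point we obtain a potential in $H^2(\R^3)$. As in Lemma~\ref{lem:equiv}, the continuity equation forces the Lorenz condition, and this potential defines a growing mode.

\section{Solving the equivalent problem}\label{sec:solve}
\subsection{The orbits of a neutral pinch}
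In a neutral pinch $\Phi$ is constant, and we may take $\Phi=0$. Also $|A(r)|\to\infty$ as $r\to\infty$, because $I\ne0$.

\begin{lemma}\label{lem:mono}
In a neutral pinch $A'(r)\ne0$ for all $r>0$. Thus the pinch is magnetically dominated.
\end{lemma}
\begin{proof}
Assume that $A\to-\infty$; the other case is symmetric. By \eqref{eq:trans}, $A'$ is a non-trivial solution of a linear second order equation on $(0,\infty)$, so its zeros there are simple. The pressure $P(r)$ depends only on the value $A(r)$, and $(\frac12A'^2+P)'=-A'^2/r$. Hence $A$ never returns to the value that it has at a critical point $r_0\ge0$. This means that $A(r)<A(r_0)$ for all $r>r_0$.

Suppose that $A'(r_1)=0$ with $r_1>0$. Every minimum point of $A$ on $[0,r_1]$ is critical, so the only one is $r_1$. Thus $A>A(r_1)$ to the left of $r_1$, and $A<A(r_1)$ to the right. This forces $A''(r_1)=0$, a contradiction.
\end{proof}

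\begin{lemma}[Absence of resonances]\label{lem:nonres}
In a neutral pinch $\Pi=0$ on $\fL_1$, for every species and every $b$.
\end{lemma}
\begin{proof}
\textbf{Step 1. The angle of precession.}
Along an orbit with $L\ne0$, the radial momentum satisfies
\[
v_r^2=W(r):=c+2qpA(r)-\frac t{r^2}-q^2A(r)^2-\frac{q^2b^2r^2}4,
\]
where $t=L^2$ and $c=e^2-1-p^2+qbL$. The map $(x,v)\mapsto(c,p,t)$ is a submersion where $Lv_r\ne0$, so preimages of null sets are null. The function $W$ tends to $-\infty$ at $0$ and at $\infty$. By Sard's theorem its zeros are simple for almost every $(c,p,t)$.

So on almost every orbit $r$ oscillates between two consecutive simple zeros $r_1<r_2$. One full oscillation rotates the point $(x,v)$ by the angle
\[
\Theta=\int_{r_1}^{r_2}\Big(\frac{2L}{r^2}-qb\Big)W^{-1/2}\,dr.
\]
A function $h\in\ker\cD\cap\fL_1$ is constant along almost every orbit, so $h=e^{i\Theta}h$ almost everywhere. It therefore suffices to prove that every level set of $\Theta$ is null.

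Changing the signs of both $L$ and $b$ at fixed $(c,p,t)$ only changes the sign of $\Theta$. We may thus take $L=\sqrt t$. By Lemma~\ref{lem:mono} we have $A(r_1)\ne A(r_2)$, so the equations $W(r_1)=W(r_2)=0$ determine $c$ and $p$, and $(r_1,r_2,t)$ are local $C^1$ coordinates. For fixed $r_1,r_2$, both $c$ and $p$ are affine in $t$. Hence
\[
W=W_0+tW_1,\qquad W_i=(r-r_1)(r_2-r)\,w_i,
\]
with $W_i\in C^2[r_1,r_2]$ and $w_i\in C[r_1,r_2]$. At the value $t_0>0$ belonging to our orbit, $w_0+t_0w_1>0$ on $[r_1,r_2]$. Therefore $\Theta$ is holomorphic in $t$ on a vertical strip around $\Re t=t_0$. By Fubini's theorem, it suffices to show that this function is not constant. Suppose that it is. The constant is then real.

\textbf{Step 2. Complex angular momentum.}
Let $t=t_0+iy$ with $y\to+\infty$. Since $\Re W>0$, we have $|\arg W^{-1/2}|\le\pi/4$. Also $2r^{-2}-qbt^{-1/2}\to2r^{-2}$ uniformly. So for large $y$
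\[
|\Theta|\ge C^{-1}\int_{r_1}^{r_2}|W/t|^{-1/2}\,dr.
\]
By Fatou's lemma, $|W_1|^{-1/2}$ is integrable. Since $|W|\ge y|W_1|$, dominated convergence now gives
\[
\Theta=2\int_{\{W_1>0\}}r^{-2}W_1^{-1/2}\,dr+2i\int_{\{W_1<0\}}r^{-2}|W_1|^{-1/2}\,dr.
\]
As $\Theta$ is real, $W_1\ge0$. The integrability of $W_1^{-1/2}$ excludes double zeros of $W_1$, also at the end points. Hence $w_1>0$ on $[r_1,r_2]$.

\textbf{Step 3. Expansion at infinity.}
In the variable $z=t^{-1/2}$,
\[
\Theta=\int_{r_1}^{r_2}(2r^{-2}-qbz)(W_1+z^2W_0)^{-1/2}\,dr.
\]
By Step 2 this expression is holomorphic near $z=0$. It is constant along an arc, hence constant. The coefficient of $z$ is $-qb\int W_1^{-1/2}\,dr$, so $b=0$. The coefficient of $z^4$ is $\frac34\int r^{-2}W_0^2W_1^{-5/2}\,dr$, so $W_0\equiv0$. But for $b=0$, $W_0$ is a quadratic polynomial in $A(r)$ with leading coefficient $-q^2$, and $A$ is strictly monotone. This is a contradiction.
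\end{proof}

\subsection{The kernel at zero frequency}
\begin{proposition}\label{prop:nd}
A magnetically dominated pinch is non-degenerate if, for each species, either $\mu_e\le0$ or $\Pi=0$ on $\fL_1$.
\end{proposition}
\begin{proof}
\textbf{Step 1. Weak formulation.}
Let $J\in\fX_1$ satisfy $\cM_0^0J=0$, and put $U=(\phi,a)=\cG^0J$. Then $-\Delta U=J=(\cV+\cR_0^0)U$. By Lemma~\ref{lem:R} we have $\Pi h_\nu=0$, so $[J,\nu]=0$. Since $\int J\,dx$ is a multiple of $\nu$, it vanishes. The Fourier transform of $J$ is H\"older continuous, and so $\nabla U\in L^2$ and $\int j_i\bar a_i=\int|\nabla a_i|^2$ for $i=1,2$.

The components $\phi$ and $a_3$ belong to
\[
\fH=\Big\{u(r)e^{i\theta}:\int_0^\infty\big(|u'|^2+r^{-2}|u|^2\big)r\,dr<\infty\Big\},
\]
a space in which $C_c^\infty(0,\infty)e^{i\theta}$ is dense. Consider the Hermitian form
\[
\fq(U,U')=[\partial_1U,\partial_1U']+[\partial_2U,\partial_2U']-[\cV U,U']-\sum q^2\iint\mu_e\,\Pi h_U\,\overline{\Pi h_{U'}}\,dx\,dv.
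\]
We have shown that $\fq(U,U')=0$ whenever $\phi',a_3'\in\fH$ and $(a_1',a_2')$ is a multiple of $(a_1,a_2)$.

\textbf{Step 2. A splitting.}
We claim that multiplication by $\beta=\Phi'/A'$ is bounded on $\fH$. First, $j^0(0)\ne0$. Otherwise domination would give $J^0(0)=0$. The bounds $|(J^0)'|\le C|U_*|$ and $|U_*(r)|\le r\sup_{[0,r]}|J^0|$ would then force $U_*=0$ near the origin, which is excluded. Hence $|A'|\ge C^{-1}\min(r,r^{-1})$. Now $|\beta|<1$ and $\beta'=(\beta j^0-\rho^0)/A'=O(1/r)$, which proves the claim.

Write $U=U_++U_-$, where
\[
U_+=(\beta a_3,a_1,a_2,a_3),\qquad U_-=(\phi_-,0,0,0),\qquad\phi_-=\phi-\beta a_3.
\]
By Step 1, $\fq(U,U_\pm)=0$. Therefore $\fq(U_+,U_+)=\fq(U_-,U_-)$.

\textbf{Step 3. The signs.}
Write $a_3=u(r)\partial A$, so that $U_+=uU_*+(0,a_1,a_2,0)$. If $u$ has compact support in $(0,\infty)$, then testing $-\Delta U_*=\cV U_*$ with $|u|^2U_*$ gives
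\begin{equation}\label{eq:ground}
\sum_{i=1,2}[\partial_i(uU_*),\partial_i(uU_*)]-[\cV uU_*,uU_*]=\int|u'|^2(A'^2-\Phi'^2)\,dx.
\end{equation}
By density and Fatou's lemma, this holds with $\ge$ for every $a_3\in\fH$. The projection term in $\fq$ is non-negative by hypothesis. Thus
\begin{equation}\label{eq:plus}
\fq(U_+,U_+)\ge\int\Big(|\nabla a_1|^2+|\nabla a_2|^2+|u'|^2(A'^2-\Phi'^2)\Big)dx.
\end{equation}
On the other hand,
\[
\fq(U_-,U_-)=-\int|\nabla\phi_-|^2\,dx+\sum q^2\iint\mu_e|(1-\Pi)\phi_-|^2\,dx\,dv.
\]
A species with $\mu_e\le0$ makes a non-positive contribution to the sum. So does a species with $\Pi=0$ on $\fL_1$. Indeed, with $y=|(v_1,v_2)|$ we have $\partial_yf^0=\mu_ey/\jb v$, and integration by parts gives
\[
\int\mu_e\,dv_1dv_2=2\pi\int_0^\infty\jb v\,\partial_yf^0\,dy=-2\pi\jb vf^0\big|_{y=0}-2\pi\int_0^\infty\frac{yf^0}{\jb v}\,dy\le0.
\]
Hence $\fq(U_-,U_-)\le-\int|\nabla\phi_-|^2\,dx$. Comparing with \eqref{eq:plus}, we find that $\phi_-=0$ and that $a_1$, $a_2$ and $u$ are constant. So $J=-\Delta U=uJ_*$.
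\end{proof}

\subsection{The dispersion relation for long waves}
Assume that the pinch is non-degenerate. Fix $J_\sharp\in\fX_1$, without transverse components, such that $[J_\sharp,U_*]=1$. Fix also a bounded functional $\varpi$ on $\fX_1$ with $\varpi(J_*)=1$.

\begin{proposition}\label{prop:disp}
There is a set $\mathbb S_0\subset\mathbb S\setminus\{0\}$, without accumulation points in $\mathbb S$, with the following property. Let $\Lambda\in\mathbb T_\delta$, with $\sigma/\lambda$ in a fixed compact subset of $\mathbb S\setminus\mathbb S_0$. For small $\eps$ the system
\begin{equation}\label{eq:border}
\cM^\Lambda J=d\,J_\sharp,\qquad\varpi(J)=1
\end{equation}
has a unique solution $(J,d)\in\fX_1\times\C$. It is continuous in $\Lambda$, and
\begin{equation}\label{eq:disp}
d(\Lambda)=\frac\ell{2\pi}S(\Lambda)-2ib\,\Xi+O(\eps^2Z_*^2),
\end{equation}
where $S(\lambda,\sigma)=(I^2+Q^2)(\lambda^2+\sigma^2)+4IQ\lambda\sigma$.
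\end{proposition}
\begin{proof}
\textbf{Step 1. Solvability.}
The maps $(J,d)\mapsto(\cM_s^0J-dJ_\sharp,\varpi(J))$ form a Fredholm family on $\mathbb S$. Let $(J,d)$ be in the kernel at $s=0$. Pairing with $U_*$ and using Lemma~\ref{lem:M} gives $d=0$. Then $J$ is a multiple of $J_*$, and $\varpi(J)=0$ gives $J=0$. So the singular set $\mathbb S_0$ of this family is discrete and does not contain $0$.

By the norm convergence in Lemma~\ref{lem:M} and compactness, the same maps with $\cM^\Lambda$ in place of $\cM_s^0$ have uniformly bounded inverses for small $\eps$. This gives existence, uniqueness and continuity.

\textbf{Step 2. The size of the correction.}
Write $\cR=\cR^\Lambda$. Lemma~\ref{lem:G} and $\cV\nu=0$ give
\begin{equation}\label{eq:Mexp}
\cM^\Lambda J=(1-\cV\cG^0)J-\cR\cG^0J-(\cV+\cR)\cH J-\frac\ell{4\pi}[J,\nu]\cR\nu.
\end{equation}
For $J=J_*$ the first and last terms vanish. By Lemmas~\ref{lem:R} and~\ref{lem:G}, $\cM^\Lambda J_*=O(\eps Z_*)$. Step 1 then shows that the solution of \eqref{eq:border} satisfies
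\[
J-J_*=O(\eps Z_*),\qquad\text{and consequently}\qquad\cH J=O(\eps^{2-}),\quad[J,\nu]=O(\eps^{1-}).
\]
Now pair \eqref{eq:border} with $\nu$. Neither $J_\sharp$ nor the range of $\cV$ contributes. Using \eqref{eq:R1} and \eqref{eq:R2} we get
\[
[J,\nu]=[\cR U_*,\nu]+O(\eps^{2-})=-2\Xi+O(\eps^{2-}).
\]

\textbf{Step 3. The value of $d$.}
Pair \eqref{eq:border} with $U_*$. The first term of \eqref{eq:Mexp} drops out by \eqref{eq:trans} and the symmetry of $\cV$ and $\cG^0$. By Step 2 and Lemmas~\ref{lem:R} and~\ref{lem:G}, the other three terms give
\begin{align*}
-[\cR\cG^0J,U_*]&=-[\cR U_*,U_*]+O(\eps^2Z_*^2)=-2ib\,\Xi+O(\eps^2Z_*^2),\\
-[\cH J,J_*]-[\cR\cH J,U_*]&=-[\cH J_*,J_*]+O(\eps^{3-})=\frac\ell{2\pi}\kappa^2(I^2-Q^2)+O(\eps^2),\\
-\frac\ell{4\pi}[J,\nu][\cR\nu,U_*]&=\frac\ell\pi\,\Xi^2+O(\eps^{3-}).
\end{align*}
Their sum is $d$, and $\kappa^2(I^2-Q^2)+2\Xi^2=S(\Lambda)$.
\end{proof}

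\section{Proofs of the main theorems}\label{sec:proofs}
\subsection{The straight case}
\begin{proof}[Proof of Theorem~\ref{thm2}]
Complex conjugation turns a mode with parameters $(\lambda,k)$ into one with parameters $(\bar\lambda,-k)$. So it suffices to treat one sign of $k$.

(a) Let $b=0$, so that $Z_*=1$, and let $k>0$. The polynomial $S(z,i)$ has the simple root
\[
z_0=\frac{I^2-Q^2-2iIQ}{I^2+Q^2}.
\]
By \eqref{eq:bennett}, $\Re z_0>0$. The other root is $-\bar z_0$. Take an arbitrarily small disc $\mathbb D\subset\{\Re z>0\}$ centred at $z_0$, such that $i/z\notin\mathbb S_0$ on $\partial\mathbb D$. By \eqref{eq:disp},
\[
\frac{2\pi\,d(kz,ik)}{k^2\log(1/k)}\longrightarrow S(z,i)\qquad\text{uniformly on }\partial\mathbb D\text{ as }k\to0.
\]
For small $k$, Lemma~\ref{lem:wind} gives a singular point $(kz,ik)$ with $z\in\mathbb D$. Lemma~\ref{lem:equiv} gives the growing mode.

(b) Again $Z_*$ is bounded. Take $k$ with $bIk<0$, and let $\lambda_k$ be the square root in the statement. Let $\Lambda=(\lambda_kz,ik)$, with $z$ in an arbitrarily small disc centred at $1$. As $k\to0$ we have $\sigma/\lambda\to0\notin\mathbb S_0$, $\ell\sim\frac12\log(1/|k|)$ and $\eps^2=o(k)$. So \eqref{eq:disp} gives
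\[
\frac{d(\lambda_kz,ik)}{2|bIk|}\longrightarrow z^2-1
\]
uniformly. We conclude as in (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Pinches of class (ii) are non-degenerate by Proposition~\ref{prop:nd}. For class (i) we use Lemmas~\ref{lem:mono} and~\ref{lem:nonres} as well.

Consider any non-degenerate pinch. If $b=0$, Theorem~\ref{thm2}(a) applies. Let $b\ne0$. By \eqref{eq:bennett} there is a disc $\mathbb D\subset\{|s|<1\}$, centred at $-Q/I$, whose boundary avoids $\mathbb S_0$. For $\lambda>0$ and $s\in\mathbb D$, the points $(\lambda,\lambda s)$ lie in a fixed cone $\mathbb T_\delta$. By \eqref{eq:disp},
\[
\lambda^{-1}d(\lambda,\lambda s)\longrightarrow-2ib(Q+Is)\qquad\text{uniformly on }\partial\mathbb D\text{ as }\lambda\to0.
\]
Lemma~\ref{lem:wind} shows that $\cM^\Lambda$ has a singular point in $\mathbb T$. By Lemmas~\ref{lem:equiv} and~\ref{lem:tube} it has one of the form $(\lambda_0,ik_0)$ with $k_0$ real.

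The family $\lambda\mapsto\cM^{(\lambda,ik_0)}$ is invertible for large $\Re\lambda$, so $\lambda_0$ is an isolated singular point. Lemma~\ref{lem:persist} now gives a singular point, and hence a growing mode, for every real $k$ near $k_0$.
\end{proof}

\subsection{The toroidal case}
\begin{proof}[Proof of Theorem~\ref{thm3}]
By Theorem~\ref{thm1} the pinch has growing modes. Take any one, with parameters $(\lambda_0,k)$ and current $J$, and let $\Lambda=(\lambda_0,ik)$. Square integrable solutions of the transport equation \eqref{eq:linV} and of Maxwell's equations \eqref{eq:linM} are determined by their sources. So $J$ is non-zero and supported in $\Omega$, the fields are those of the potential $\cG^\Lambda J$, and $f$ is given by \eqref{eq:f}. Hence $\lambda_0$ is a singular point of $\lambda\mapsto\cM^{(\lambda,ik)}$, regarded as a family on $L^2(\Omega)$.

This singular point is isolated by Lemma~\ref{lem:equiv} and the analytic Fredholm theorem. By Lemma~\ref{lem:ring}, we may apply Lemma~\ref{lem:persist} on arbitrarily small discs centred at $\lambda_0$. We obtain singular points $\lambda_n\to\lambda_0$ of $\cM_n^\lambda$. They give growing modes, as explained in Section~\ref{sec:equivtor}.
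\end{proof}

\section{Properties of the operators}\label{sec:properties}
\subsection{The straight case}
\begin{lemma}[Properties of $\cR^\Lambda$]\label{lem:R}
We have $\Pi h_\nu=\Pi h_{U_*}=0$. As $\eps\to0$, the operator $\cR=\cR^\Lambda$ stays bounded from $\fY$ to $\fX$, and
\begin{gather}
\|\cR\nu\|+\|[\cR\,\cdot\,,\nu]\|=O(\eps Z),\qquad\|\cR U_*\|+\|[\cR\,\cdot\,,U_*]\|=O(\eps Z_*),\label{eq:R1}\\
[\cR\nu,U_*]=2\Xi+O(\eps^{2-}),\qquad[\cR U_*,\nu]=-2\Xi+O(\eps^{2-}),\label{eq:R2}\\
[\cR U_*,U_*]=2ib\,\Xi+O(\eps^2Z_*^2).\label{eq:R3}
\end{gather}
\end{lemma}
\begin{proof}
Boundedness follows from $|m|\le\eps w$ and \eqref{eq:res}. Put $\zeta=x_1+ix_2$ and $h_*=h_{U_*}=\hv_3\partial A-\partial\Phi$. The equations of motion give
\[
h_\nu=\cD\zeta,\qquad h_*=\cD g_*,\qquad\text{where}\quad g_*=\frac{v_1+iv_2}q+ib\zeta.
\]
Let $g$ be $\zeta$ or $g_*$, and let $Z_g$ be $Z$ or $Z_*$ accordingly. Define $g_\eps$ by replacing $\zeta$ with $\zeta\chi(\eps x)$, where $\chi\in C_c^\infty$ is radial and equals $1$ on the unit disc. By \eqref{eq:decay},
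\[
\|g_\eps\|_\fL+\eps^{-1}\|\cD g-\cD g_\eps\|_\fL\le CZ_g.
\]
In particular $\cD g$ lies in the closure of the range of $\cD$, so $\Pi\cD g=0$. Since $\cT^*=\bar\tau-\cD$,
\begin{align*}
\cT^{-1}\cD g&=g_\eps+\cT^{-1}\big(\cD g-\cD g_\eps-\tau g_\eps\big),\\
(\cT^*)^{-1}\cD g&=-g_\eps+(\cT^*)^{-1}\big(\cD g-\cD g_\eps+\bar\tau g_\eps\big).
\end{align*}
The two expressions in parentheses are $O(\eps Z_g)$ in $\fL$, so both left-hand sides are $O(Z_g)$. This proves \eqref{eq:R1}.

Write $(u,u')_m=\sum q^2\iint m\,u\,\overline{u'}\,dx\,dv$, so that $[\cR U,U']=(\cT^{-1}h_U,h_{U'})_m$. Insert either of the two identities, and move the remaining resolvent onto the other factor. For $g,g'\in\{\zeta,g_*\}$ this gives
\begin{align*}
(\cT^{-1}\cD g,\cD g')_m&=(g_\eps,\cD g')_m+O(\eps^2Z_gZ_{g'})\\
&=-(\cD g,g_\eps')_m+O(\eps^2Z_gZ_{g'}).
\end{align*}
Since $|h_*|\le C\jb x^{-1}$, removing the cut-off from $(g_\eps,h_*)_m$ or from $(h_*,g_\eps)_m$ costs $O(\eps^3)$. The function $\zeta\bar h_*$ is real, and the symmetry of $\cV$ gives
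\[
(h_*,\zeta)_m=(\zeta,h_*)_m=[\cV(\lambda\zeta,0,0,-\sigma\zeta),U_*]=-\int\zeta\,\big(\lambda\,\overline{\partial\rho^0}+\sigma\,\overline{\partial j^0}\big)\,dx=2\Xi.
\]
All these integrals converge absolutely. Finally $(g_*,h_*)_m=ib(\zeta,h_*)_m$, because $m\bar h_*$ is even in $(v_1,v_2)$. This proves \eqref{eq:R2} and \eqref{eq:R3}.
\end{proof}

\begin{lemma}[Properties of $\cG^\Lambda$]\label{lem:G}
On $\fX_1$ we have $\cG^\Lambda=\cG^0+\cH+\frac\ell{4\pi}[\,\cdot\,,\nu]\nu$, where, as $\eps\to0$,
\begin{gather*}
\|\cH\|_{\fX\to\fY}=O(\eps^{1-}),\qquad\|\cH J_*\|_\fY+\|[\cH\,\cdot\,,J_*]\|=O(\eps^{2-}),\\
[\cH J_*,J_*]=-\frac\ell{2\pi}\kappa^2(I^2-Q^2)+O(\eps^2).
\end{gather*}
\end{lemma}
\begin{proof}
With $K_0$ the modified Bessel function, the convolution kernel of $\cG^\Lambda$ is
\[
\frac{K_0(\kappa|x|)}{2\pi}=-\frac{\log|x|}{2\pi}+\omega(\kappa|x|)+\frac\ell{2\pi},\qquad 2\pi\omega(z)=K_0(z)+\log\frac z2+\gamma_E.
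\]
Let $\cH$ be convolution with $\omega(\kappa|x|)$. The decomposition follows, since $\int J\,dx=\frac12[J,\nu]\nu$ on $\fX_1$.

Near zero, $\omega=O(|z^2\log z|)$ and $\omega'=O(|z\log z|)$. At infinity, in closed subsectors of the right half-plane, $\omega=O(\log|z|)$ and $\omega'=O(1/|z|)$. Thus $|\omega|+|\omega'|\le C_c|z|^c$ there for every $c\in(0,1)$. Since $\jb x^c$ has finite $\fY$-norm, the Hilbert--Schmidt norm of $\cH$ is $O(\eps^c)$. Moving the derivative in $J_*=\partial J^0$ onto the kernel gives $|\cH J_*|\le C\eps^{1+c}\jb x^c$. The same bound holds with $\bar\kappa$ in place of $\kappa$, and this controls $[\cH\,\cdot\,,J_*]$.

Finally $\Delta\,\omega(\kappa|x|)=\kappa^2K_0(\kappa|x|)/2\pi$. Two integrations by parts give
\[
[\cH J_*,J_*]=-\kappa^2[\cG^\Lambda J^0,J^0]=-\kappa^2\Big(\frac\ell{2\pi}(I^2-Q^2)+O(1)\Big).\qedhere
\]
\end{proof}

\begin{lemma}[Properties of $\cM^\Lambda$]\label{lem:M}
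For $s\in\mathbb S$ we have $\cM^0_sJ_*=0$ and $[\cM_s^0\,\cdot\,,U_*]=0$. If $\eps\to0$ and $\Lambda/\eps\to(\lambda',\sigma')\in\mathbb T$, then $\cM^\Lambda\to\cM^0_{\sigma'/\lambda'}$ in the operator norm of $\fX_1$.
\end{lemma}
\begin{proof}
The first two identities follow from \eqref{eq:trans}, the symmetry of $\cV$ and $\cG^0$, and $\Pi h_*=0$.

Given $h\in\fL$, let $u=(\lambda'+\sigma'\Pi\hv_3\Pi)^{-1}\Pi h\in\ker\cD$. Then
\[
\eps\cT^{-1}h-u=\eps\cT^{-1}(h-\eps^{-1}\tau u).
\]
The expression in parentheses converges to $h-(\lambda'+\sigma'\hv_3)u$. This limit is orthogonal to $\ker\cD$, so it lies in the closure of the range of $\cD$. On that closure the uniformly bounded operators $\eps\cT^{-1}$ tend strongly to zero, because $\eps\cT^{-1}\cD g=\eps(g-\cT^{-1}\tau g)=O(\eps)$ for $g$ in the domain of $\cD$. Hence $\eps\cT^{-1}h\to u$, and $\cR^\Lambda\to\cR^0_{\sigma'/\lambda'}$ strongly.

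As $\cG^0$ is compact, $\cR^\Lambda\cG^0$ converges in norm. The last two terms of \eqref{eq:Mexp} have operator norm $O(\eps^{1-})$ by Lemmas~\ref{lem:R} and~\ref{lem:G}.
\end{proof}

\subsection{The toroidal case}
\begin{lemma}\label{lem:ring}
In the setting of Section~\ref{sec:equivtor}, $\cM_n^\lambda\to\cM^{(\lambda,ik)}$ in the operator norm of $L^2(\Omega)$, locally uniformly on $\{\Re\lambda>0\}$.
\end{lemma}
\begin{proof}
Let $\lambda_n\to\lambda$ with $\Re\lambda>0$, and write $R=R_n$ and $\Lambda=(\lambda,ik)$. The kernel of $\cG_n^{\lambda_n}$ is
\[
\int_{-\pi R}^{\pi R}\frac{e^{-\lambda_nD}}{4\pi D}\,e^{iN_ns/R}\,\mathsf O(s/R)\Big(1+\frac{y_2}R\Big)ds.
\]
Here $\mathsf O$ is the rotation between the frames at the two points, and $D$ is their distance:
\[
D^2=|x-y|^2+4(R+x_2)(R+y_2)\sin^2\frac s{2R}.
\]
For $x,y\in\Omega$ and large $n$, $D^2$ is comparable to $|x-y|^2+s^2$, and $|\nabla_xD|\le1$. So the kernel and its $x$-gradient are bounded by $C/|x-y|$. By dominated convergence they converge, uniformly away from the diagonal, to
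\[
\int_\R\frac{e^{-\lambda\sqrt{|x-y|^2+s^2}}}{4\pi\sqrt{|x-y|^2+s^2}}\,e^{iks}\,ds=\frac{K_0(\kappa|x-y|)}{2\pi}
\]
and its gradient. Schur's test gives $\cG_n^{\lambda_n}\to\cG^\Lambda$ in norm from $L^2(\Omega)$ to $H^1(\Omega)$. The limit is compact by Rellich's theorem. The operators $\cK_n^{\lambda_n}$ are uniformly bounded, so it remains to prove that they converge strongly to $\cV+\cR^\Lambda$.

Fix $U\in H^1(\Omega)$. Its fields in the toroidal frame converge in $L^2(\Omega)$ to $-\nabla_{ik}\phi-\lambda a$ and $\nabla_{ik}\times a$. Hence the functions $f_n$ in \eqref{eq:fn} solve $(\lambda_n+\cD_n)f_n=F_n$, where $F_n$ converges in $L^2$ to the right-hand side $F$ of \eqref{eq:linV}. The $f_n$ are bounded in $L^2$ and supported in a fixed compact set, on which the coefficients of $\cD_n$ converge uniformly. So every weak limit solves $\cT f=F$ in distributions.

The space $C_c^1(\R^5)$ is invariant under the flow, and is therefore a core for $\cD$ in $L^2(\R^5)$. Thus the weak limit lies in the domain of $\cD$, is unique, and is given by \eqref{eq:f}. Finally, skew-adjointness gives
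\[
\Re\lambda_n\iint|f_n|^2\frac\varrho R=\Re\iint F_n\bar f_n\frac\varrho R\longrightarrow\Re\iint F\bar f=\Re\lambda\iint|f|^2.
\]
So $f_n\to f$ strongly, and the currents converge in $L^2(\Omega)$.
\end{proof}

\section{Construction of example equilibria}\label{sec:examples}
\subsection{The Bennett pinch}
Take two species with charges of opposite signs and
\[
\mu=C\exp\big(-(e-\beta p)/T\big),
\]
where $C>0$, $T>0$ and $\beta\in(-1,1)$ depend on the species. Choose them so that $c=T/(q\beta)$ is the same positive number for both species, and so that $\sum qn=0$, where $n=C\int e^{-(\jb v-\beta v_3)/T}dv$. With $\Phi=0$ we get $\rho^0=0$ and $j^0=e^{A/c}\sum q\beta n$. The field equation is solved by
\[
A=-2c\log(1+r^2/r_B^2),\qquad 8c/r_B^2=\sum q\beta n.
\]
This is the relativistic form of Bennett's equilibrium \cite{Bennett}. It is neutral and satisfies \eqref{eq:decay} with $\gamma=4$. By Theorem~\ref{thm1} it is unstable for all such parameters and all $b$. For $b=0$ every sufficiently long wave is unstable, with $\lambda\sim|k|$.

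\subsection{Compactly supported pinches}
Take two species with $q=\pm1$, a number $\beta\in(0,1)$, and $\mu=\Psi(e-q\beta p)$. Here $\Psi\in C^1(\R)$ is positive on $(-\infty,1)$ and zero elsewhere, and need not be monotone. With $\Phi=0$ the charge density vanishes by the symmetry $v_3\mapsto-v_3$. Since $(\hv_3-q\beta)f^0$ is a $v_3$-derivative, the remaining equation is
\[
-\Delta A=\mathcal J(A),\qquad\mathcal J(A)=2\beta\int\Psi(\jb v-\beta v_3-\beta A)\,dv.
\]
The function $\mathcal J\ge0$ is $C^1$, and it is positive exactly when $\beta A>\sqrt{1-\beta^2}-1$. For the radial solution with $A(0)=0$, the quantity $rA'$ is negative and non-increasing on $(0,\infty)$. So the solution is global and decreases to $-\infty$. We obtain a compactly supported neutral pinch, which occupies a disc $r\le r_0$.

From now on let $\Psi(y)=(1-y)_+^3$ and $V=\mathcal J'(A)$. Then $V>0$ exactly for $r<r_0$.

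\begin{lemma}\label{lem:poinc}
For every $\eta>0$ there is $r_\eta>r_0+1$ such that
\[
\min_{c\in\C}\int V|\psi-c|^2\,dx\le(1+\eta)\int_{r<r_\eta}|\nabla\psi|^2\,dx\qquad\text{for all }\psi\in H^1(\{r<r_\eta\}).
\]
\end{lemma}
\begin{proof}
It suffices to prove the inequality on $\R^2$, with constant $1$, for $\psi\in H^1_{loc}$ with $\nabla\psi\in L^2$. Indeed, counterexamples on growing discs, normalised by $\int V\psi=0$ and $\int V|\psi|^2=1$, would by Rellich's theorem have a limit that violates it.

We treat each angular Fourier mode separately. For the modes $\pm1$, \eqref{eq:ground} gives $\int V|\psi|^2\le\int|\nabla\psi|^2$. The higher modes follow, since their angular derivatives are larger.

For radial $\psi$ we use a standard test function argument, as in \cite{Chen}. The integrand defining $\mathcal J$ is log-concave in $(v,A)$. Marginals of log-concave functions are log-concave \cite{Pre}, so $\mathcal J/\mathcal J'$ is non-decreasing. On $[0,r_0)$, the function $\chi=2j^0/V+rA'$ therefore satisfies
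\[
(r^2j^0)'=rV\chi,\qquad-\chi'\ge rj^0.
\]
In particular $\int_0^{r_0}rV\chi\,dr=0$, and $\chi$ has exactly one zero $r_*$. By the Cauchy--Schwarz inequality,
\[
|\psi(r)-\psi(r_*)|^2\le|\chi(r)|\,\Big|\int_{r_*}^r\frac{|\psi'|^2}{|\chi'|}\,ds\Big|.
\]
Multiply by $rV$, integrate, and exchange the order of integration. This gives
\[
\int_0^{r_0}V|\psi-\psi(r_*)|^2r\,dr\le\int_0^{r_0}|\psi'|^2\frac{s^2j^0}{|\chi'|}\,ds\le\int_0^{r_0}|\psi'|^2s\,ds.\qedhere
\]
\end{proof}

\subsection{Unstable rings without axisymmetric growing modes}
\begin{proof}[Proof of Theorem~\ref{thm4}]
\textbf{Step 1. The rings.}
Fix $b\in\R$ and $\eta\in(0,1)$, let $R$ be large, and let $\Omega=\{r<r_0+1\}$. For $r<R/4$ we prescribe the total magnetic field
\[
\nabla\times\Big(\frac{RA(r)}\varrho\,\mathbf e_3\Big)+\frac{bR}\varrho\,\mathbf e_3,
\]
where $\mathbf e_3$ is now the azimuthal unit vector. We cut off the potential and the toroidal component smoothly in $R/4<r<R/2$. The electric field is zero. For $r<R/4$ the quantities $e=\jb v$ and $p=\varrho v_3+qRA$ are conserved. Put
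\[
f^0_R=\mu(e,p):=(1-\eta)\Psi(e-q\beta p/R)\quad\text{for }x\in\Omega,
\]
and $f_R^0=0$ elsewhere. For large $R$ this function vanishes near $\partial\Omega$, so it solves the stationary Vlasov equation. Its charge density is zero and its current is azimuthal.

Define $B^{ext}$ as the prescribed field minus the Biot--Savart field of this current. (Some external field is unavoidable for a finite-energy equilibrium in $\R^3$ \cite{GS}.) We have constructed a ring. As $\eta\to0$ and $R\to\infty$, these rings converge to the neutral pinch above, so they are eventually unstable by Theorem~\ref{thm3}. It remains to exclude axisymmetric growing modes for each fixed $\eta$ and all sufficiently large $R$.

\textbf{Step 2. The energy identity.}
We use the energy method of \cite{LS07}, together with the particle number constraint as in \cite{HZ2}. Given an axisymmetric growing mode, put $\psi=-\varrho E_3/\lambda$. Faraday's law gives
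\[
|B|\ge|\nabla\psi|/\varrho,\qquad\varrho(E+\hv\times B)_3=-(\lambda+\hv\cdot\nabla)\psi.
\]
Let $\cD_R$ be the transport operator of the ring. The linearised Vlasov equation becomes
\begin{equation}\label{eq:u}
f=q\mu_p\psi+|\mu_e|u,\qquad(\lambda+\cD_R)u=q\hv\cdot E.
\end{equation}
Let $n=\int|\mu_e|\,dv$, which is the same for both species. Then $\mu_p=q\beta|\mu_e|/R$ and $\int\hv|\mu_e|\,dv=(q\beta\varrho n/R)\,\mathbf e_3$.

Multiply the second equation of \eqref{eq:u} by $|\mu_e|\bar u$, integrate, and sum over the species. Add the energy identity for Maxwell's equations, take real parts and divide by $\Re\lambda$. With spatial integrals over $\R^3$, the result is
\[
\sum\iint|\mu_e||u|^2+\int\big(|E|^2+|B|^2\big)=\frac{2\beta^2}{R^2}\int n|\psi|^2.
\]
Integrating the same equation against $|\mu_e|$ gives $\iint|\mu_e|u=-(\beta/R)\int n\psi$. By the Cauchy--Schwarz inequality, $\iint|\mu_e||u|^2\ge(\beta/R)^2|\int n\psi|^2/\int n$. Therefore
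\begin{equation}\label{eq:en}
\int\big(|E|^2+|B|^2\big)\le\frac{2\beta^2}{R^2}\min_{c\in\C}\int n|\psi-c|^2.
\end{equation}

\textbf{Step 3. Conclusion.}
The volume element is $2\pi\varrho\,dx$, so \eqref{eq:en} implies
\[
\int_{r<r_\eta}\frac R\varrho\,|\nabla\psi|^2\,dx\le\min_{c\in\C}\int_\Omega2\beta^2n\,\frac\varrho R\,|\psi-c|^2\,dx.
\]
As $R\to\infty$, $2\beta^2n\varrho/R\to(1-\eta)V$ uniformly on $\Omega$. Take $c=\int V\psi/\int V$ on the right. Apply Lemma~\ref{lem:poinc} to the main term and Poincar\'e's inequality on $\Omega$ to the error. This gives
\[
(1-o(1))\int_{r<r_\eta}|\nabla\psi|^2\,dx\le(1-\eta^2+o(1))\int_{r<r_\eta}|\nabla\psi|^2\,dx,
\]
where the $o(1)$ terms do not depend on the mode. So for large $R$ the function $\psi$ is constant on $\Omega$. Then \eqref{eq:en} gives $E=B=0$, which contradicts the definition of a growing mode.
\end{proof}

\begin{thebibliography}{99}
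\bibitem{BA} J. Ben-Artzi. Instability of nonmonotone magnetic equilibria of the relativistic Vlasov--Maxwell system. \emph{Nonlinearity}, 24:3353--3389, 2011.

\bibitem{BH} J. Ben-Artzi and T. Holding. Instabilities of the relativistic Vlasov--Maxwell system on unbounded domains. \emph{SIAM J. Math. Anal.}, 49:4024--4063, 2017. arXiv:1505.05672.

\bibitem{Bennett} W. H. Bennett. Magnetically self-focussing streams. \emph{Phys. Rev.}, 45:890--897, 1934.

\bibitem{BGT} D. Bian, Y. Guo and I. Tice. Linear instability of Z-pinch in plasma: inviscid case. \emph{Math. Models Methods Appl. Sci.}, 31, 2021.

\bibitem{Chen} M.-F. Chen. \emph{Eigenvalues, Inequalities, and Ergodic Theory}. Springer, 2005.

\bibitem{Gav} L. Gavassino. Bounds on transport from hydrodynamic stability. arXiv:2301.06651, 2023.

\bibitem{GS} R. T. Glassey and W. A. Strauss. Remarks on collisionless plasmas. \emph{Contemp. Math.}, 28:269--279, 1984.

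\bibitem{Guo} Y. Guo. Stable magnetic equilibria in collisionless plasmas. \emph{Comm. Pure Appl. Math.}, 50:891--933, 1997.

\bibitem{HSSW} M. P. Heller, A. Serantes, M. Spali\'nski and B. Withers. Rigorous bounds on transport from causality. \emph{Phys. Rev. Lett.}, 130:261601, 2023.

\bibitem{HZ1} J. Holmer and K. Z. Zhang. Equilibria for the Vlasov--Maxwell system related to plasma confinement. arXiv:2608.06780, 2026.

\bibitem{HZ2} J. Holmer and K. Z. Zhang. Split Hamiltonian structure for Vlasov--Maxwell equations and cylindrical pinch equilibria. arXiv:2611.29164, 2026.

\bibitem{Kato} T. Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1995.

\bibitem{KS} M. Kruskal and M. Schwarzschild. Some instabilities of a completely ionized plasma. \emph{Proc. Roy. Soc. London A}, 223:348--360, 1954.

\bibitem{Lin} Z. Lin. Linear instability of Vlasov--Maxwell systems revisited: a Hamiltonian approach. \emph{Kinet. Relat. Models}, 15, 2022. arXiv:2107.12441.

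\bibitem{LS07} Z. Lin and W. A. Strauss. Linear stability and instability of relativistic Vlasov--Maxwell systems. \emph{Comm. Pure Appl. Math.}, 60:724--787, 2007.

\bibitem{LS08} Z. Lin and W. A. Strauss. A sharp stability criterion for the Vlasov--Maxwell system. \emph{Invent. Math.}, 173:497--546, 2008.

\bibitem{NS} T. T. Nguyen and W. A. Strauss. Linear stability analysis of a hot plasma in a solid torus. \emph{Arch. Ration. Mech. Anal.}, 211, 2014. arXiv:1308.1177.

\bibitem{Pre} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

\bibitem{RT} F. Rousset and N. Tzvetkov. A simple criterion of transverse linear instability for solitary waves. \emph{Math. Res. Lett.}, 17:157--169, 2010.

\bibitem{RACS} P. G. F. Russell, T. D. Arber, M. Coppins and J. Scheffel. Linear stability of the collisionless, large Larmor radius Z-pinch. \emph{Phys. Plasmas}, 4(7), 1997.

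\bibitem{Sh} V. D. Shafranov. The stability of a cylindrical gaseous conductor in a magnetic field. \emph{Soviet J. Atomic Energy}, 1, 1956.

\bibitem{ZR} V. E. Zakharov and A. M. Rubenchik. Instability of waveguides and solitons in nonlinear media. \emph{Soviet Phys. JETP}, 38:494--500, 1974.

\bibitem{Zhang} K. Z. Zhang. Linear stability analysis of the relativistic Vlasov--Maxwell system in an axisymmetric domain. \emph{SIAM J. Math. Anal.}, 51, 2019. arXiv:1808.02598.
\end{thebibliography}
\end{document}
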